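\documentclass{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}
\renewcommand{\o}{\mathfrak o}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fX}{\mathfrak X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Fp}{\overline{\mathbb F}_p}
\newcommand{\N}{\mathrm N}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

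\title[Partial weight one]{Hilbert modular forms of partial weight one\\ and uniform power savings in the level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
Let $F$ be a totally real field and $k$ a weight with at least one entry equal to one. We prove that the Hilbert modular forms of weight $k$ and principal level $\p$ span a space of dimension $O(\N\p^{3}p^{-1+\eps})$, for every prime ideal $\p$ of residue characteristic $p$. For primes of degree one this is $\mathrm{vol}^{2/3+\eps}$, and theta series show that $2/3$ is the true exponent. The trace formula saves only a logarithm. The result follows from a bound for each individual type, which is uniform in the ramification away from $p$. The proof uses neither Hecke operators nor Galois representations. It rests on reduction modulo $p$, on test vectors with integral Whittaker functions, and on Galois conjugation of types.

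\section*{Introduction}
A Weyl law counts the automorphic representations whose spectral parameters lie in a large box. One would also like to count those whose parameters take one prescribed value. There are two cases.
\begin{itemize}
\item The prescribed representation is square-integrable. Then it has a pseudo coefficient, and the trace formula gives a dimension formula.
\item The prescribed representation lies in a continuous family of tempered representations. Then no test function isolates it, and the trace formula gives only an upper bound of the size $\mathrm{vol}/\log\mathrm{vol}$.
\end{itemize}
In the second case the truth is expected to be smaller by a power of the volume. We prove this at all prime levels for Hilbert modular forms of partial weight one, and we find the exact exponent at primes of degree one.

\subsection*{The classical example}
A holomorphic form of weight one generates a limit of discrete series, which is the point $s=0$ of the family $\mathcal J(\mathrm{sign},1,s)$. For cusp forms of prime level $p$ and quadratic character, Duke \cite{Du} obtained the exponent $11/12$, and Michel and Venkatesh \cite{MV} the exponent $6/7$. These arguments need the Galois representations of Deligne and Serre \cite{DeS} to have finite image. Over a totally real field the image is finite in parallel weight one \cite{RT}.

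\subsection*{Mixed similarity classes}
Palm \cite{Pa} divides the cuspidal spectrum of $\GL(2)$ into similarity classes. A class fixes the square-integrable local factors, and fixes each principal series factor up to its parameter $s_v$. It is \emph{mixed} if both kinds occur at infinity. Palm deduces from his Weyl law that the number of members with vanishing archimedean parameters is at most of the order of the volume of the class, and he points to \cite{Du,MV} for the cases in which more is known.

Suppose that the archimedean principal series of a mixed class over a totally real field are $\mathcal J(\mathrm{sign},1,s_v)$. Then the members with $s_v=0$ are the forms of \emph{partial weight one}. Their Galois representations \cite{Ja} have infinite projective image, so Duke's method does not apply. They need not have complex multiplication, as Moy and Specter \cite{MS} showed.

\subsection*{Other work on exact multiplicities}
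For cohomological forms over fields with a complex place, Calegari and Emerton \cite{CE} and Marshall \cite{Ma} save a power in the tower of levels $\p^r$ with $\p$ fixed. Marshall \cite{Ma} and Fu \cite{Fu} save a power in the weight. Stubley \cite{St} studies forms of partial weight one in a fixed Hida family. All of these results work at one fixed prime. For varying prime level, the bound of Finis, Grunewald and Tirao \cite{FGT} for Bianchi forms saves a logarithm. We know of no published power saving at prime level for partial weight one.

\section*{The main result: A bound for every type}
Let $F$ be totally real of degree $n\ge2$, with ring of integers $\o$ and set of real embeddings $\Sigma$. Throughout, $k=(k_\tau)_{\tau\in\Sigma}$ is a tuple of positive integers with
\[ k_{\tau_1}=1\quad\text{for some }\tau_1\in\Sigma .\]
No parity condition is imposed. Implied constants depend only on $F$, $k$ and $\eps$.

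Let $\Gamma(\n)\subset\SL_2(\o)$ be the principal congruence subgroup, and $M_k(\Gamma(\n))$ the space of holomorphic forms of weight $k$. For a representation $R$ of $\SL_2(\o/\n)$ put
\[ m_k(R)=\dim\Hom_{\SL_2(\o/\n)}\bigl(R,M_k(\Gamma(\n))\bigr).\]
We call an irreducible $R$ a \emph{type}. It is a tensor product of local types $R_\p$. The trivial bound is $m_k(R)\ll\dim R$.

For odd $q$, all but six irreducible representations of $\SL_2(\F_q)$ have the form $\sigma(\eta)\cong\sigma(\eta^{-1})$. Here $\eta$ is a character of the split or the non-split torus with $\eta^2\neq1$, and the dimension is $q+1$ or $q-1$ respectively. The \emph{order} $e(\sigma(\eta))$ is the order of $\eta$. To every other local type we give the order $1$.

\begin{mainthm}[Uniform bound for types]\label{A}
Let $R$ be a type of $\SL_2(\o/\n)$. Let $p$ be a prime number such that no prime above $p$ divides $\n$ twice. Then for every $\p\mid p$,
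\[ m_k(R)\ll\dim R\,\left(\frac1p+\frac1{e(R_\p)^{1-\eps}}\right).\]
\end{mainthm}
The residue degree of $\p$ is arbitrary, and so is the ramification of $R$ away from $p$.

\section*{Applications of the bound}
\subsection*{Dimensions}
Let $\Gamma_1(\n)$ consist of the matrices that are upper triangular unipotent modulo $\n$.

\begin{mainthm}[Power saving in the level]\label{B}
Let $p$ divide $\N\n$, and suppose that no prime above $p$ divides $\n$ twice. Then for $\Gamma=\Gamma(\n)$ and for $\Gamma=\Gamma_1(\n)$,
\[ \dim M_k(\Gamma)\ll[\SL_2(\o):\Gamma]\;p^{-1+\eps}.\]
\end{mainthm}
This saves a power of the index whenever $\n$ is a prime ideal, or is generated by a prime number. For $\p$ of degree one, it bounds $\dim M_k(\Gamma_1(\p))$ by the square root of the index, up to a factor $p^\eps$.

\begin{mainthm}[The exact exponent]\label{C}
There is an integer $N_0$, depending only on $F$, such that for all $p\nmid N_0$ and all primes $\p$ of norm $p$,
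\[ p^{2}\ll\dim M_k(\Gamma(N_0\p))\ll p^{2+\eps}.\]
\end{mainthm}
If $k$ is not parallel, all these forms are cusp forms.

\subsection*{Similarity classes}
\begin{mainthm}\label{D}
Let $\fX$ be a similarity class whose factor at $\tau\in\Sigma$ is a discrete series of weight $k_\tau$ if $k_\tau\geq2$, and is $\mathcal J(\mathrm{sign},1,s_\tau)$ if $k_\tau=1$. Let $\lambda$ be an irreducible representation of $\GL_2(\o/\n)$ that occurs in every member of $\fX$. Let $\n$, $p$ and $\p$ be as in Theorem \ref{A}, and let $e$ be the order of a constituent of $\lambda_\p$ restricted to $\SL_2$. Then
\[ \#\{\pi\in\fX: s_\tau(\pi)=0\text{ whenever }k_\tau=1\}\ll\dim\lambda\,\left(\frac1p+\frac1{e^{1-\eps}}\right).\]
\end{mainthm}

\section*{Outline and organization of the material}
Suppose for simplicity that $\p$ has degree one, and write $\eta$ as the $a$-th power of the Teichm\"uller character. A suitable vector in a form of type $\sigma(\eta)$ reduces modulo $p$ to a form of level prime to $p$. At the embedding $\tau$ that belongs to $\p$, the reduction has weight
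\[ p(k_\tau-1)+1+a. \]
For $k_\tau\ge2$ this has size $p$ and nothing is gained. For $k_\tau=1$ it is $1+a$. We may choose which embedding belongs to $\p$, and Galois conjugation brings $a$ down to about $p/e$. So the forms embed in a small space.

\subsection*{Sections 1 and 2} We prove Theorems \ref{A}--\ref{D}, taking three propositions for granted.

\subsection*{Sections 3--5} We prove the two geometric propositions. The reduction from level $p$ to level one goes back to Serre \cite{Se}, and we use the partial Frobenius operators of Diamond and Sasaki \cite{DS}. The count of sections by leading exponents follows Okounkov \cite{Ok}. Lemma \ref{nef} is an easy case of the description of the ample cone conjectured by Tian and Xiao \cite{TX} and proved by Yang \cite{Ya}.

\subsection*{Section 6} We construct the test vectors. Stickelberger's theorem is applied to Whittaker functions in a related way in \cite{CNS}.

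\section*{Potential further investigations}
The results have four limitations. They save nothing for types of bounded order, so they do not show that forms with complex multiplication dominate. They use one rational prime at a time, so they save little when $\N\n$ has only small prime factors. For primes of higher degree we do not claim that the exponent is optimal. Finally, the method needs holomorphy, and says nothing about the multiplicities of Maass eigenvalues.

\part*{Part I --- The multiplicity bound}

\section{The bound for a type}

\subsection{Notation}
Let $\fd$ be the different of $F$, and put $K=\max k_\tau$. For a fractional ideal $\fb$ define
\[ \Gamma_\fb(\n)=\left\{\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(F):\ a,d\in1+\n,\ b\in\n\fb,\ c\in\n\fb^{-1}\right\}.\]
Fix a set $\mathfrak B\ni\o$ of integral representatives of the narrow class group. For the sake of Theorem \ref{D} we work with an arbitrary $\fb\in\mathfrak B$, and we write $\Gamma(\n)=\Gamma_\fb(\n)$. Conjugation by $\mathrm{diag}(\beta,1)$, for a finite id\`ele $\beta$ generating $\fb$, identifies $\Gamma(\o)/\Gamma(\n)$ with $\SL_2(\o/\n)$. This group acts on $M_k(\Gamma(\n))$ by $\gamma f=f|\gamma^{-1}$, where
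\[ (f|\gamma)(z)=\prod_\tau(\tau(c)z_\tau+\tau(d))^{-k_\tau}f(\gamma z).\]
Every $f\in M_k(\Gamma(\n))$ has a Fourier expansion
\[ f(z)=\sum_{\nu\in(\n\fb\fd)^{-1}}c_\nu(f)\,\mathrm e^{2\pi i\tr(\nu z)} .\]
The space has a basis whose coefficients lie in a number field and have bounded denominators \cite{Ra,Sh}.

The integer $N_0$ is fixed in Lemma \ref{theta}. It is divisible by $(2n)!$, by the discriminant of $F$, and by the norms of the ideals in $\mathfrak B$.

\subsection{Reduction modulo $p$}
Let $p\nmid N_0$, and fix an isomorphism $\C\cong\overline\Q_p$. Put $\|f\|=\sup_\nu|c_\nu(f)|_p$. If $\|f\|\le1$, we write $\overline f$ for the reduction of the Fourier expansion.

We identify $\Sigma$ with the set of ring homomorphisms $\o\to\Fp$. Frobenius induces a permutation $\phi$ of $\Sigma$. For $\q\mid p$, let $\Sigma_\q$ be the set of $\tau$ whose kernel divides $\q$. Thus $p^{|\Sigma_\q|}=\N\q$, and the sets $\Sigma_\p$ with $\p$ prime are the orbits of $\phi$. For $\kappa\in\Z^\Sigma$ define
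\[ (\Phi_\q\kappa)_\tau=\begin{cases}p\,\kappa_{\phi\tau},&\tau\in\Sigma_\q,\\ \kappa_\tau,&\tau\notin\Sigma_\q.\end{cases}\]

For $t\in(\o/\q)^\times$ put $\langle t\rangle=\mathrm{diag}(t,t^{-1})\in\SL_2(\o/\q)$, and let $[\,\cdot\,]$ denote the Teichm\"uller lift. The character of an eigenvector $u$ of this torus can be written uniquely as
\[ \langle t\rangle u=\prod_{\tau\in\Sigma_\q}[\tau(t)]^{-j_\tau}\,u,\qquad0\le j_\tau\le p-1,\]
where the $j_\tau$ are not all equal to $p-1$ on any orbit of $\phi$. We set $j_\tau=0$ outside $\Sigma_\q$ and say that $u$ has \emph{digits} $j$.

Let $\m$ be a multiple of $N_0$ prime to $p$, and put
\[\Delta=\Gamma(N_0)/\Gamma(\m)\subset\SL_2(\o/\m).\]
For $\fr\mid p$, let $\overline M_\kappa(\fr,\m)$ be the space of geometric Hilbert modular forms over $\Fp$ of weight $\kappa$ for $\Gamma_{\fb\fr}(\m)$; see Section \ref{geometry}. The group $\Delta$ acts on it, and its elements are determined by their Fourier expansions.

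\subsection{Three statements from Parts II and III}

\begin{proposition}[The weight of a reduction]\label{weight}
Let $\fr\mid\q\mid p$. Let $f\in M_k(\Gamma(\m\q))$ have digits $j$, and suppose that $\|\gamma f\|\le1$ for all $\gamma\in\SL_2(\o/\q)$. Suppose that all exponents of $\overline f$ lie in $(\m\fr\fb\fd)^{-1}$, which is automatic for $\fr=\q$. Then $\overline f$ is the Fourier expansion of a form
\[ g\in\overline M_{\Phi_\fr k-j}(\fr,\m).\]
The assignment $f\mapsto g$ commutes with $\Delta$.
\end{proposition}

We call a tuple $\mu$ of positive integers \emph{balanced} if $p\min\mu_\tau\ge n\max\mu_\tau$ on every orbit of $\phi$.

\begin{proposition}[Dimensions in characteristic $p$]\label{dimension}
Let $W$ be a finite-dimensional representation of $\Delta$ over $\Fp$. Let $\mu$ be balanced, and let $\kappa_\tau<\mu_\tau$ for all $\tau$. Then
\[ \dim\Hom_\Delta\bigl(W,\overline M_\kappa(\fr,\m)\bigr)\ll\dim W\prod_\tau\mu_\tau,\]
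with a constant depending only on $F$.
\end{proposition}

In the next statement $q$ is a power of $p$, an embedding $\F_{q^2}\subset\Fp$ is fixed, and $T$ is the Teichm\"uller character of $\F_{q^2}^\times$. The two tori are the subgroups of order $Q=q-1$ and $Q=q+1$. After inverting $\eta$ if necessary, we can write
\begin{equation}\label{defa} \eta=T^a,\qquad0<a<Q/2.\end{equation}
A \emph{Whittaker functional} is a linear form that transforms under the upper triangular unipotent group by a non-trivial character.

\begin{proposition}[The test vector]\label{vector}
There is a non-zero $v\in\sigma(\eta)$ such that
\begin{enumerate}
\item $\langle t\rangle v=T(t)^av$ for all $t\in\F_q^\times$;
\item $|\ell(\gamma v)|_p\le|\ell(v)|_p$ for all $\gamma\in\SL_2(\F_q)$ and all Whittaker functionals $\ell$.
\end{enumerate}
\end{proposition}

\subsection{Lattices}\label{lattices}
Let $R$ be a type of $\SL_2(\o/\n)$. Choose a finite extension of $\Q_p$, with ring of integers $\mathcal O$, over which $R$, the space $M_k(\Gamma(\n))$ with its action, and all vectors and characters used below are defined. Let $\Lambda\subset R$ be a stable $\mathcal O$-lattice.

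Let $V^\circ$ be the set of equivariant maps $\alpha\colon R\to M_k(\Gamma(\n))$ over this field such that $\|\alpha(u)\|\le1$ for all $u\in\Lambda$. This is a free $\mathcal O$-module of rank $m_k(R)$. If $\overline{\alpha(u)}=0$ for all $u\in\Lambda$, then $\alpha$ is divisible by a uniformizer in $V^\circ$. Hence
\[ V=V^\circ\otimes_{\mathcal O}\Fp \]
has dimension $m_k(R)$, and its elements can be regarded as maps from $\Lambda$ to formal Fourier series over $\Fp$.

\begin{lemma}[The trivial bound]\label{trivial}
For every type $R$ we have $m_k(R)\ll\dim R$.
\end{lemma}
\begin{proof}
Put $\m=N_0\n$, and take any $p$ prime to $\m$. By Proposition \ref{weight} with $\q=\o$, the space $V$ embeds in $\Hom_\Delta(\Lambda\otimes\Fp,\overline M_k(\o,\m))$. Apply Proposition \ref{dimension} with all $\mu_\tau=2K$.
\end{proof}

\subsection{The bound in terms of $a$}
Now let $p\nmid N_0$ and $\p\mid p$, and write $q=\N\p=p^d$. Choose the isomorphism $\C\cong\overline\Q_p$ so that $\tau_1\in\Sigma_\p$. We use $\tau_1$ to identify $\o/\p$ with $\F_q\subset\Fp$.

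\begin{theorem}\label{core}
Let $R$ be as in Theorem \ref{A}, with $R_\p=\sigma(\eta)$ and $a$ as in \eqref{defa}. Then
\[ m_k(R)\ll\dim R\,\left(\frac1p+\frac aq\right).\]
\end{theorem}

\begin{proof}
We may take $\n=\m\q$ with $\m$ as above and $\q=\p\fr$ dividing $p$. We may also assume that $R$ is non-trivial at each prime dividing $\q$. Write $R=\sigma(\eta)\otimes R'\otimes R''$ according to $\n=\p\cdot\fr\cdot\m$. A non-trivial irreducible representation of $\SL_2(\F_{q'})$ has dimension at least $(q'-1)/2$. Therefore
\begin{equation}\label{dimR} \N\q\cdot\dim R''\ll\dim R.\end{equation}

Let $v$ be the vector of Proposition \ref{vector}, and let $\Lambda_\p$ be the $\mathcal O$-span of its translates. Choose stable lattices $\Lambda'\subset R'$ and $\Lambda''\subset R''$. Form $V$ from $\Lambda=\Lambda_\p\otimes\Lambda'\otimes\Lambda''$, and put $W=\Lambda''\otimes\Fp$.

\emph{Step 1: boundedly many vectors suffice.} Let $U$ be the upper triangular unipotent subgroup of $\SL_2(\o/\q)$. It multiplies Fourier coefficients by $p$-th roots of unity, and these reduce to $1$. So every $\alpha\in V$ is $U$-invariant.

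The reduction of an irreducible representation of $\SL_2(\F_{p^i})$ has at most $2^i$ composition factors. This follows from \cite[Propositions 1.1 and 1.3]{D1} by restriction from $\GL_2$. Each factor has one-dimensional coinvariants under the unipotent subgroup. Moreover, the diagonal torus has order prime to $p$. Hence there are at most $2^n$ torus eigenvectors $u_i\in\Lambda_\p\otimes\Lambda'$ whose images span the $U$-coinvariants of the reduction. In the same way choose at most $2^n$ torus eigenvectors $u_i'\in\Lambda'$ for $\Lambda'$. Define
\[ V_0=\{\alpha\in V:\ \alpha(v\otimes u'_i\otimes w)=0\text{ for all }i\text{ and all }w\in\Lambda''\}.\]
By $U$-invariance, the elements of $V_0$ vanish on all of $v\otimes\Lambda'\otimes\Lambda''$.

\emph{Step 2: the quotient $V/V_0$.} For $\alpha\in V^\circ$, the forms $\alpha(v\otimes u_i'\otimes w)$ satisfy the hypotheses of Proposition \ref{weight}, with both ideals equal to $\q$. We obtain an injection
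\[ V/V_0\hookrightarrow\bigoplus_i\Hom_\Delta\bigl(W,\overline M_{\kappa^{(i)}}(\q,\m)\bigr),\qquad\kappa^{(i)}=\Phi_\q k-j^{(i)},\]
where $j^{(i)}$ are the digits of $v\otimes u'_i$. On $\Sigma_\p$ these digits are given by
\[ \sum_{l=0}^{d-1}j_{\phi^l\tau_1}\,p^l=q-1-a.\]
The top digit belongs to $\tau_0=\phi^{-1}\tau_1$, and it equals $p-1-\lfloor ap/q\rfloor$. Since $k_{\tau_1}=1$, we get
\begin{equation}\label{small} \kappa^{(i)}_{\tau_0}=pk_{\tau_1}-j_{\tau_0}=1+\lfloor ap/q\rfloor .\end{equation}
The other entries of $\kappa^{(i)}$ are at most $pK$ on $\Sigma_\q$, and at most $K$ elsewhere. Put
\[ \mu_\tau=\begin{cases}2nK+\lfloor ap/q\rfloor,&\tau=\tau_0,\\ 2pK,&\tau\in\Sigma_\q\setminus\{\tau_0\},\\ 2K,&\tau\notin\Sigma_\q.\end{cases}\]
As $p>2n$, we have $2nK\le\mu_{\tau_0}\le2pK$, so $\mu$ is balanced. Proposition \ref{dimension} gives
\[ \dim V/V_0\ll\dim R''\cdot\frac{\N\q}{p}\left(1+\frac{ap}q\right).\]

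\emph{Step 3: the subspace $V_0$.} This space is spanned by reductions of elements $\alpha\in V^\circ$. Take such an $\alpha$, a vector $y\in\Lambda'\otimes\Lambda''$, and an exponent $\nu\notin(\m\fr\fb\fd)^{-1}$. The unipotent subgroup at $\p$ is represented by the translations in $\m\fr\fb$. Hence
\[ \ell(x)=c_\nu\bigl(\alpha(x\otimes y)\bigr) \]
is a Whittaker functional on $\sigma(\eta)$. We know that $|\ell(v)|_p<1$. By Proposition \ref{vector}, it follows that $|\ell|_p<1$ on $\Lambda_\p$.

Thus for every $u\in\Lambda$, all exponents of $\overline{\alpha(u)}$ lie in $(\m\fr\fb\fd)^{-1}$. Apply Proposition \ref{weight} to the forms $\alpha(u_i\otimes w)$. By Step 1, this embeds $V_0$ in a sum of at most $2^n$ spaces $\Hom_\Delta(W,\overline M_\kappa(\fr,\m))$. In each of them $\kappa_\tau\le pK$ on $\Sigma_\fr$ and $\kappa_\tau\le K$ elsewhere. We take $\mu_\tau=2pK$ on $\Sigma_\fr$ and $\mu_\tau=2K$ elsewhere, and obtain
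\[ \dim V_0\ll\dim R''\cdot\N\fr\le\dim R''\cdot\frac{\N\q}p.\]
Adding the two bounds and using \eqref{dimR} proves the theorem.
\end{proof}

The hypothesis $k_{\tau_1}=1$ was used only in \eqref{small}.

\subsection{Galois conjugation}
Let $L\subset\C$ be the Galois closure of $F$.

\begin{lemma}\label{galois}
Let $R$ be a type with $R_\p=\sigma(\eta)$, and let $\iota\in\mathrm{Aut}(\C/L)$. Then there is a type $R^*$ of the same group with
\[ \dim R^*=\dim R,\qquad m_k(R^*)=m_k(R),\qquad R^*_\p=\sigma(\iota\circ\eta).\]
\end{lemma}
\begin{proof}
We use Shimura's reciprocity law \cite[\S1]{Sh}. Applying $\iota$ to the Fourier coefficients is a semilinear bijection of $M_k(\Gamma(\n))$. It carries the action of $\SL_2(\o/\n)$ to its conjugate by a matrix $\mathrm{diag}(1,u)\in\GL_2(\o/\n)$. Take for $R^*$ the corresponding conjugate of $R\otimes_{\C,\iota}\C$. The class of $\sigma(\iota\circ\eta)$ is unchanged by this conjugation, because the representation extends to $\GL_2(\F_q)$.
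\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{trivial}, we may assume that $p\nmid N_0$ and $R_\p=\sigma(\eta)$. Let $e$ be the order of $\eta$, so that $\eta=T^{u_0Q/e}$ with $(u_0,e)=1$. Let $c_0$ be the conductor of the maximal abelian subfield of $L$, and put $c=(e,c_0)$. The conjugates of $\eta$ over $L$ include $T^{uQ/e}$ for all $u$ with
\[ (u,e)=1,\qquad u\equiv u_0\bmod c.\]
By inclusion and exclusion, the number of such $u$ in $[1,Y]$ is at least
\[ \frac Yc\prod_{l\mid e}\left(1-\frac1l\right)-\prod_{l\mid e}2,\]
where $l$ runs over primes. So there is one with $u\ll e^\eps$. By Lemma \ref{galois} we may assume that $a\ll qe^{-1+\eps}$. Now apply Theorem \ref{core}.
\end{proof}

\section{Counting forms}

\subsection{Dimension bounds}
\begin{proof}[Proof of Theorem \ref{B}]
Let $\p\mid(p,\n)$ have norm $q$. Let $H$ be the image of $\Gamma$ in $\SL_2(\o/\n)$. Then
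\[ \dim M_k(\Gamma)=\sum_Rm_k(R)\dim R^H,\qquad[\SL_2(\o):\Gamma]=\sum_R\dim R\cdot\dim R^H .\]
By Lemma \ref{trivial} we may assume $p\nmid N_0$. The weights $\dim R\cdot\dim R^H$, once normalized, form a product probability measure on the types. In both cases each representation of $\SL_2(\F_q)$ has mass $O(1/q)$. Each torus has at most $e$ characters of order $e$. So the mean value of $e(R_\p)^{-1+\eps}$ is
\[ \ll\frac1q\Bigl(1+\sum_{e\mid q^2-1}e^\eps\Bigr)\ll q^{-1+3\eps}.\]
Since $q\geq p$, the claim follows from Theorem \ref{A}.
\end{proof}

\subsection{Theta series}
Let $E=F(\sqrt{-1})$, and extend each $\tau$ to $E$. For a tuple $\kappa$ of positive integers and a periodic function $\xi$ on $\o_E$, put
\[ \theta_{\kappa,\xi}(z)=\sum_{x\in1+3\o_E}\xi(x)\prod_\tau\tau(x)^{\kappa_\tau-1}\,\mathrm e^{2\pi i\tr(x\overline xz)}.\]

\begin{lemma}\label{theta}
There is an integer $N_0$, depending only on $F$, with the following properties for all $\kappa$ and all $\fb\in\mathfrak B$.
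\begin{enumerate}
\item The series $\theta_{\kappa,1}$ is a non-zero element of $M_\kappa(\Gamma_\fb(N_0))$.
\item Let $\p\nmid N_0$. Then $M_\kappa(\Gamma_\fb(N_0\p))$ contains $\sigma(\eta)$ for every character $\eta$ of the norm-one group of $\o_E/\p\o_E$ with $\eta^2\ne1$.
\end{enumerate}
Both properties persist when $N_0$ is replaced by a multiple.
\end{lemma}
\begin{proof}
These are the theta series of the Weil representation of $\SL_2(\mathbb A_F)$ attached to the norm form of $E$; see \cite[\S1]{JL}. The archimedean Schwartz function has weight $\kappa$. The finite one does not depend on $\kappa$, and its stabilizer is open. This gives $N_0$.

If $\xi$ is a function on $\o_E/\p\o_E$, then $\theta_{\kappa,\xi}$ has level $N_0\p$. The map $\xi\mapsto\theta_{\kappa,\xi}$ is equivariant for the Weil representation of $\SL_2(\o/\p)$, whose $\eta$-eigenspace is the irreducible representation $\sigma(\eta)$ \cite[\S4.1]{Bu}.

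An integer $x\in\o_E$ with $x\overline x=1$ is a root of unity, and $x\equiv1\bmod3$ then forces $x=1$. So $c_1(\theta_{\kappa,\xi})=\xi(1)$. This proves (1). It also proves (2), because each eigenspace contains a function with $\xi(1)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The upper bound is Theorem \ref{B}. Lemma \ref{theta} provides at least $(p-3)/2$ inequivalent representations, each of dimension at least $p-1$.
\end{proof}

\subsection{Similarity classes}
\begin{proof}[Proof of Theorem \ref{D}]
The members of $\fX$ share a central character. Let $\mathcal A$ be the space of ad\`elic cusp forms with this central character that are lowest weight vectors of weight $k$ at infinity. The representation $\mathcal J(\mathrm{sign},1,0)$ has a lowest weight vector of weight one. Hence the representations to be counted give linearly independent elements of $\Hom_{\GL_2(\widehat\o)}(\lambda,\mathcal A)$.

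By strong approximation, such an element is determined by its restrictions to the sets $\SL_2(F\otimes\mathbb R)\times\{\mathrm{diag}(\beta,1)\}$, one for each $\fb\in\mathfrak B$. These restrictions lie in $\Hom_{\SL_2(\o/\n)}(\lambda,M_k(\Gamma_\fb(\n)))$. The constituents of $\lambda$ on $\SL_2(\o/\n)$ are conjugate under $\GL_2(\o/\n)$, so all of them have order $e$ at $\p$. Apply Theorem \ref{A} to each.
\end{proof}

\part*{Part II --- Hilbert modular forms in characteristic $p$}

\section{The moduli spaces}\label{geometry}
Let $p\nmid N_0$ and $\fr\mid p$. The group $\Gamma_{\fb\fr}(\m)$ belongs to the moduli problem of the abelian varieties $\C^\Sigma/(\fb\fr+\o z)$, with real multiplication, polarization and full level $\m$ structure. Write $\fb\fr=x\fb'$ with $x$ totally positive and $\fb'\in\mathfrak B$. The substitution $z=xz'$ identifies this problem with the one for $\fb'$, and it only rescales the Fourier exponents. In particular, only finitely many varieties of level $N_0$ occur as $p$ and $\fr$ vary.

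Let $X_\fr(\m)$ be the fibre over $\Fp$ of Rapoport's integral model of the connected variety. It carries Hodge line bundles $\omega_\tau$. We put
\[ \omega^\kappa=\bigotimes_\tau\omega_\tau^{\kappa_\tau},\qquad\omega=\bigotimes_\tau\omega_\tau,\qquad\overline M_\kappa(\fr,\m)=H^0(X_\fr(\m),\omega^\kappa).\]
We use the following standard facts.

\subsection*{(G1) The expansion principle \cite{Ra,Ka}}
The variety $X_\fr(\m)$ is smooth and irreducible of dimension $n$. It is a finite \'etale Galois cover of $X_\fr(N_0)$ with group $\Delta$, where we represent $\Delta$ by matrices congruent to $1$ modulo $p^2$. A section of $\omega^\kappa$ over the ordinary locus is determined by its Fourier expansion. A complex form for $\Gamma_{\fb\fr}(\m)$ with $p$-integral coefficients reduces to a section on $X_\fr(\m)$.

\subsection*{(G2) Partial Hasse invariants \cite{Go,GO,AG}}
There are sections $h_\tau$ of $\omega_{\phi^{-1}\tau}^p\otimes\omega_\tau^{-1}$ with Fourier expansion $1$. Their zero divisors $Z_\tau$ are smooth, proper and transversal. The complement of their union is the ordinary locus. On $Z_\tau$, the bundle $\omega_{\phi^{-1}\tau}^p\otimes\omega_\tau$ is trivial. Indeed, Verschiebung there identifies $H^1_{\mathrm{dR},\tau}/\omega_\tau\cong\omega_\tau^{-1}$ with $\omega_{\phi^{-1}\tau}^p$.

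\subsection*{(G3) The Igusa cover \cite{Ka,DR}}
Let $f$ have weight $k$ for the subgroup of $\Gamma_{\fb\fr}(\m)$ defined by $c\in p^2(\fb\fr)^{-1}$, with character $\prod_\tau[\tau(d)]^{-j_\tau}$. Suppose that $\|f\|\le1$. Then $\overline f$ is the expansion of a section of $\omega^{k-j}$ over the ordinary locus of $X_\fr(\m)$, and this assignment commutes with $\Delta$.

To obtain the section, one restricts $f$ to the special fibre of the moduli scheme with $\mu_{p^2}$-level structure, which is the irreducible Igusa cover. There each $\omega_\tau$ has a tautological trivialization with constant expansion, and these absorb the character.

\subsection*{(G4) Partial Frobenius \cite[\S9.8]{DS}, \cite{D2}}
Dividing an abelian variety by the $\fr$-part of the kernel of Frobenius defines a morphism $X_\fr(\m)\to X_\o(\m)$. It pulls $\omega^\kappa$ back to $\omega^{\Phi_\fr\kappa}$. On Tate objects it corresponds to the inclusion $\fb\fr+\o z\subset\fb+\o z$, so it preserves Fourier expansions up to a non-zero constant. Thus the expansion of any element of $\overline M_\kappa(\o,\m)$ is also the expansion of an element of $\overline M_{\Phi_\fr\kappa}(\fr,\m)$.

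\subsection*{(G5) Compactifications \cite{Ra,Ch}}
The variety $X_\fr(N_0)$ has a smooth projective toroidal compactification $\overline X$. The $\omega_\tau$ and $h_\tau$ extend to it, and $h_\tau$ has no zero on the boundary. By the Koecher principle, every section of $\omega^\kappa$ extends to $\overline X$. The sections of some power $\omega^b$ embed $X_\fr(N_0)$ in projective space. The compactifications exist over $\Z[1/N_0,\zeta_{N_0}]$, so $b$ and the intersection number $(\omega^n)$ are bounded in terms of $F$ alone.

\section{The weight of a reduction}

\begin{proof}[Proof of Proposition \ref{weight}]
Let $f_0$ be the average of $f$ over the translations in $\m\fr\fb$. Its expansion consists of the terms of $f$ with exponent in $(\m\fr\fb\fd)^{-1}$. Hence $\|f_0\|\le1$ and $\overline{f_0}=\overline f$. The form $f_0$ also has digits $j$, so (G3) applies to it.

Multiply the resulting section by $\prod_{\tau\in\Sigma_\fr}h_\tau^{k_\tau}$. We obtain a section $g$ of $\omega^{\Phi_\fr k-j}$ over the ordinary locus, with expansion $\overline f$. Each step commutes with $\Delta$. It remains to show that $g$ has no pole along any $Z_\tau$.

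Define rational numbers
\[ x_\tau=\sum_{i\ge1}j_{\phi^{-i}\tau}\,p^{-i}.\]
They satisfy $px_{\phi\tau}-x_\tau=j_\tau$. They also satisfy $0\le x_\tau<1$, because the digits on an orbit are not all $p-1$. Let $N$ be a common denominator. Then $\prod_\tau h_\tau^{Nx_\tau}$ has weight $Nj$, and so
\[ G=g^N\prod_\tau h_\tau^{Nx_\tau} \]
has weight $N\Phi_\fr k$ and expansion $\overline f{}^N$.

Consider the polynomial
\[ \prod_{\gamma\in\SL_2(\o/\q)}\bigl(Y-(\gamma f)^N\bigr)=Y^r+f_1Y^{r-1}+\dots+f_r.\]
Here $f_i\in M_{iNk}(\Gamma(\m))$, and $\|f_i\|\le1$ by hypothesis. By (G1) and (G4), $\overline{f_i}$ is the expansion of a section $g_i$ of $\omega^{iN\Phi_\fr k}$ on the whole of $X_\fr(\m)$. Comparing expansions gives
\[ G^r+g_1G^{r-1}+\dots+g_r=0.\]
Since $X_\fr(\m)$ is normal, $G$ is regular everywhere.

Let $Z$ be a component of $Z_\tau$. Along $Z$, the section $h_\tau$ has a simple zero and the other Hasse invariants have none. Hence $\ord_Zg\ge-x_\tau>-1$. This order is an integer, so it is non-negative.
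\end{proof}

\section{The dimension bound}

\subsection{Positivity}
\begin{lemma}\label{nef}
If $\mu$ is balanced, then $\omega^\mu$ is nef on $\overline X$. For every $\mu\in\Z^\Sigma$, the top self-intersection of $\omega^\mu$ is $(\omega^n)\prod_\tau\mu_\tau$.
\end{lemma}
\begin{proof}
Let $C\subset\overline X$ be an irreducible curve, and let $d_\tau$ be the degree of $\omega_\tau$ on $C$. By (G2),
\[ d_\tau\le p\,d_{\phi^{-1}\tau}\quad\text{if }C\not\subset Z_\tau,\qquad d_\tau=-p\,d_{\phi^{-1}\tau}\quad\text{if }C\subset Z_\tau.\]
In both cases, $d_{\phi^{-1}\tau}<0$ implies $|d_\tau|\ge p\,|d_{\phi^{-1}\tau}|$.

Let $M$ be the maximum of $|d_\tau|$ on an orbit. Then all $d_\tau$ on the orbit are at least $-M/p$, and hence one of them equals $M$. Summing over the orbit, we find
\[ \sum_\tau\mu_\tau d_\tau\ge M\Bigl(\min\mu_\tau-\frac np\max\mu_\tau\Bigr)\ge0.\]
This proves the first claim.

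Now write $\omega_\tau$ also for the numerical class. By (G2),
\[ p^2\omega_{\phi^{-1}\tau}^2-\omega_\tau^2=(p\,\omega_{\phi^{-1}\tau}+\omega_\tau)\cdot Z_\tau=0.\]
Going once around an orbit shows that $\omega_\tau^2=0$ for all $\tau$. The second claim follows by expanding $(\sum_\tau\mu_\tau\omega_\tau)^n$.
\end{proof}

\subsection{Leading exponents}
\begin{proof}[Proof of Proposition \ref{dimension}]
Lemma \ref{theta} gives a non-zero complex form of weight $\mu-\kappa$ and level $N_0$. After scaling, it reduces to a non-zero section on $X_\fr(N_0)$. Multiplying by this section, we may assume that $\kappa=\mu$.

Choose a point $x_0\in X_\fr(N_0)$ and sections $s_0,\dots,s_n$ of $\omega^b$ such that $s_0(x_0)\ne0$ and the $s_i/s_0$ are local coordinates at $x_0$. They are also local coordinates at a point $x\in X_\fr(\m)$ above $x_0$. For a non-zero section $s$, let $\ord s\in\Z_{\ge0}^n$ be the lexicographically least exponent in its Taylor series at $x$. This is additive on products, and we put $\ord0=\infty$.

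For non-zero $\alpha\in\Hom_\Delta(W,\overline M_\mu(\fr,\m))$, put $\ord\alpha=\min_w\ord\alpha(w)$. Let $A$ be the set of these values. It is finite, and we may assume that it is not empty. For $\nu\in A$, the Taylor coefficient at $\nu$ embeds $\{\ord\alpha\ge\nu\}/\{\ord\alpha>\nu\}$ in the dual of $W$. Hence
\begin{equation}\label{count} \dim\Hom_\Delta(W,\overline M_\mu(\fr,\m))\le|A|\dim W.\end{equation}

Let $\nu=\ord\alpha$ and $N=|\Delta|$. The vectors $w$ with $\ord\alpha(w)>\nu$ form a proper subspace of $W$. Since $\Fp$ is infinite, some $w$ avoids all $\Delta$-translates of this subspace. For this $w$, the product $\prod_{\delta\in\Delta}\alpha(\delta w)$ is $\Delta$-invariant and has order $N\nu$. It descends to a section of $\omega^{N\mu}$ on $\overline X$.

Put $\mathcal L=\omega^\mu\otimes\omega^b$, and let $B=A+\{0,\mathbf e_1,\dots,\mathbf e_n\}$, where the $\mathbf e_i$ are the unit vectors. For every $\nu\in B$, the vector $N\nu$ is the order of a section of $\mathcal L^N$. Let $B_r$ be the set of sums of $r$ elements of $B$. Multiply $r$ such sections with a monomial of degree $nN$ in $s_0,\dots,s_n$. This shows that every vector
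\[ N\nu+i,\qquad\nu\in B_r,\quad i\in\{0,\dots,N-1\}^n,\]
is the order of a section of $\mathcal L^{rN}\otimes\omega^{bnN}$. These vectors are distinct, so the sections are linearly independent.

By Lemma \ref{nef}, $\mathcal L$ is nef. The asymptotic Riemann--Roch theorem \cite[VI.2.15]{Ko} therefore gives, as $r\to\infty$ with all other data fixed,
\begin{equation}\label{upper} N^n|B_r|\le(\mathcal L^n)\frac{(rN)^n}{n!}+o(r^n).\end{equation}

The set $B$ spans $\mathbb R^n$ affinely. Insert its points one at a time in lexicographic order. This produces a triangulation of its convex hull with at least $|B|-n$ simplices of dimension $n$. For each simplex, consider the combinations of its vertices with positive integer coefficients of sum $r$. These are $\binom{r-1}n$ points of $B_r$, and they lie in the interior of the simplex dilated by $r$. Hence
\[ |B_r|\ge(|B|-n)\binom{r-1}n.\]
Compare this with \eqref{upper} and let $r\to\infty$. By Lemma \ref{nef},
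\[ |A|\le|B|\le(\mathcal L^n)+n=(\omega^n)\prod_\tau(\mu_\tau+b)+n\ll\prod_\tau\mu_\tau.\]
The number $N$ has cancelled, so the constant does not depend on $\m$. Now \eqref{count} completes the proof.
\end{proof}

\part*{Part III --- Local harmonic analysis on $\SL_2(\F_q)$}

\section{The test vectors}
We prove Proposition \ref{vector}. Write $q=p^d$, and put
\[ \mathbf n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right),\qquad\mathbf w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right).\]

\subsection{The principal series}
Let $\eta$ be a character of the split torus. On the vectors fixed by all $\mathbf n(x)$, the torus acts through $\eta$ and $\eta^{-1}$. Let $v_1$ be such a vector with character $\eta^{-1}$, and put $v=\mathbf wv_1$. Then $v$ has character $\eta=T^a$, which is (1).

By the Bruhat decomposition, every translate of $v$ is a root of unity times either $v_1$ or some $\mathbf n(x)v$. A Whittaker functional $\ell$ satisfies $\ell(v_1)=0$ and $|\ell(\mathbf n(x)v)|_p=|\ell(v)|_p$. This is (2).

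\subsection{The cuspidal representations}
Let $\eta$ be a character of the non-split torus. Fix a non-trivial additive character $\psi$ of $\F_q$, and write $\N$ and $\mathrm{Tr}$ for the norm and trace of $\F_{q^2}/\F_q$. By \cite[\S4.1]{Bu}, $\sigma(\eta)$ is realized on the functions $\xi$ on $\F_{q^2}$ with $\xi(\zeta y)=\eta(\zeta)\xi(y)$ whenever $\N\zeta=1$. The action is
\begin{gather*}
\mathbf n(x)\xi(y)=\psi(x\N y)\xi(y),\qquad\langle t\rangle\xi(y)=\xi(ty),\\
\mathbf w\xi(y)=-\frac1q\sum_u\xi(u)\psi(\mathrm{Tr}(y^qu)).
\end{gather*}
These functions vanish at $0$. Every Whittaker functional is a multiple of the evaluation at some $y\ne0$.

We take $v=T^a$, extended by zero. Then (1) is clear, and $|v(y)|_p=1$ for $y\ne0$. For (2) we must show that every translate of $v$ takes $p$-integral values. By the Bruhat decomposition, it suffices to consider $\mathbf w\mathbf n(x)v$. After the substitution $u\mapsto y^{-q}u$, the claim becomes the following lemma.

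\begin{lemma}
For $1\le a\le q-1$ and $x\in\F_q$, the sum
\[ S(x)=\sum_{u\in\F_{q^2}^\times}T(u)^a\,\psi(x\N u+\mathrm{Tr}\,u)\]
satisfies $|S(x)|_p\le|q|_p$.
\end{lemma}
\begin{proof}
Introduce the Gauss sums
\[ g_1(m)=\sum_{y\in\F_q^\times}T(y)^{-m}\psi(y),\qquad g_2(m)=\sum_{u\in\F_{q^2}^\times}T(u)^{-m}\psi(\mathrm{Tr}\,u).\]
Let $s(m)$ be the sum of the digits of $m$ in base $p$. Stickelberger's theorem \cite[Proposition 6.13]{Wa} states that $g_i(m)$ has $p$-adic valuation $s(m)/(p-1)$ for $0\le m<q^i-1$. For $0\le m\le q-2$ put
\[ m^*=q^2-1-a-m(q+1).\]
Then $0<m^*<q^2-1$. We have $S(0)=g_2(0^*)=-g_1(0)g_2(0^*)$. For $x\ne0$, expanding $\psi(x\N u)$ in multiplicative characters gives
\[ S(x)=\frac1{q-1}\sum_{m=0}^{q-2}T(x)^m\,g_1(m)\,g_2(m^*).\]
So it suffices to prove that $s(m)+s(m^*)\ge d(p-1)$.

If $a+m\le q-1$, the expansion of $m^*$ in base $q$ is
\[ m^*=(q-1-a-m)+q(q-1-m).\]
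Hence $s(m^*)\ge s(q-1-m)=d(p-1)-s(m)$.

If $a+m\ge q$, the expansion is
\[ m^*=(2q-1-a-m)+q(q-2-m),\]
and the first summand is positive. Since $s(m+1)\le s(m)+1$, we get
\[ s(m^*)\ge1+d(p-1)-s(m+1)\ge d(p-1)-s(m).\qedhere\]
\end{proof}

This completes the proof of Proposition \ref{vector}, and with it the proofs of Theorems \ref{A}--\ref{D}.

\begin{thebibliography}{CNS}
\bibitem[AG]{AG} F. Andreatta and E. Goren, \emph{Hilbert modular forms: mod $p$ and $p$-adic aspects}, Mem. Amer. Math. Soc. 173 (2005), no. 819.
\bibitem[Bu]{Bu} D. Bump, \emph{Automorphic forms and representations}, Cambridge University Press, 1997.
\bibitem[CE]{CE} F. Calegari and M. Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. 170 (2009).
\bibitem[CNS]{CNS} K. \v{C}esnavi\v{c}ius, M. Neururer and A. Saha, \emph{The Manin constant and the modular degree}, J. Eur. Math. Soc. 26 (2024).
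\bibitem[Ch]{Ch} C.-L. Chai, \emph{Arithmetic minimal compactification of the Hilbert--Blumenthal moduli spaces}, Ann. of Math. 131 (1990).
\bibitem[DR]{DR} P. Deligne and K. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. 59 (1980).
\bibitem[DeS]{DeS} P. Deligne and J.-P. Serre, \emph{Formes modulaires de poids 1}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).
\bibitem[D1]{D1} F. Diamond, \emph{A correspondence between representations of local Galois groups and Lie-type groups}, in: $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. 320, 2007.
\bibitem[D2]{D2} F. Diamond, \emph{Geometric weight-shifting operators on Hilbert modular forms in characteristic $p$}, arXiv:2011.14128.
\bibitem[DS]{DS} F. Diamond and S. Sasaki, \emph{A Serre weight conjecture for geometric Hilbert modular forms in characteristic $p$}, J. Eur. Math. Soc. 25 (2023).
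\bibitem[Du]{Du} W. Duke, \emph{The dimension of the space of cusp forms of weight one}, Int. Math. Res. Not. 1995, no. 2.
\bibitem[FGT]{FGT} T. Finis, F. Grunewald and P. Tirao, \emph{The cohomology of lattices in $\SL(2,\C)$}, Experiment. Math. 19 (2010).
\bibitem[Fu]{Fu} W. Fu, \emph{Sharp bounds on multiplicities of Bianchi modular forms}, Ann. of Math. 200 (2024).
\bibitem[Go]{Go} E. Goren, \emph{Hasse invariants for Hilbert modular varieties}, Israel J. Math. 122 (2001).
\bibitem[GO]{GO} E. Goren and F. Oort, \emph{Stratifications of Hilbert modular varieties}, J. Algebraic Geom. 9 (2000).
\bibitem[JL]{JL} H. Jacquet and R. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114, 1970.
\bibitem[Ja]{Ja} F. Jarvis, \emph{On Galois representations associated to Hilbert modular forms}, J. Reine Angew. Math. 491 (1997).
\bibitem[Ka]{Ka} N. Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent. Math. 49 (1978).
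\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[Ma]{Ma} S. Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $\GL_2$}, Ann. of Math. 175 (2012).
\bibitem[MV]{MV} P. Michel and A. Venkatesh, \emph{On the dimension of the space of cusp forms associated to 2-dimensional complex Galois representations}, Int. Math. Res. Not. 2002.
\bibitem[MS]{MS} R. Moy and J. Specter, \emph{There exist non-CM Hilbert modular forms of partial weight 1}, arXiv:1407.3872.
\bibitem[Ok]{Ok} A. Okounkov, \emph{Brunn--Minkowski inequality for multiplicities}, Invent. Math. 125 (1996).
\bibitem[Pa]{Pa} M. Palm, \emph{Explicit $\GL(2)$ trace formulas and uniform, mixed Weyl laws}, thesis, G\"ottingen, 2012, arXiv:1212.4282.
\bibitem[Ra]{Ra} M. Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compositio Math. 36 (1978).
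\bibitem[RT]{RT} J. Rogawski and J. Tunnell, \emph{On Artin $L$-functions associated to Hilbert modular forms of weight one}, Invent. Math. 74 (1983).
\bibitem[Se]{Se} J.-P. Serre, \emph{Formes modulaires et fonctions z\^eta $p$-adiques}, in: Lecture Notes in Math. 350, 1973.
\bibitem[Sh]{Sh} G. Shimura, \emph{The special values of the zeta functions associated with Hilbert modular forms}, Duke Math. J. 45 (1978).
\bibitem[St]{St} E. Stubley, \emph{Classical forms of weight one in ordinary families}, J. Th\'eor. Nombres Bordeaux 35 (2023).
\bibitem[TX]{TX} Y. Tian and L. Xiao, \emph{On Goren--Oort stratification for quaternionic Shimura varieties}, Compos. Math. 152 (2016).
\bibitem[Wa]{Wa} L. Washington, \emph{Introduction to cyclotomic fields}, 2nd ed., Springer, 1997.
\bibitem[Ya]{Ya} D. Yang, \emph{Ampleness of automorphic line bundles on $U(2)$ Shimura varieties}, arXiv:2309.00286.
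\end{thebibliography}

\end{document}
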